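# Perverse truncations under equivariant maps, and a multiplicative decomposition theorem for all Lagrangian fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wang, Wang and Yu proved that equivariant pullbacks preserve perverse truncations for Ngô fibrations whose total spaces are rationally smooth of twice the dimension of the base. We extend their theorem to arbitrary relative dimensions, singular spaces, equivariant coefficients and morphisms of any degree, using local circle actions in place of group schemes. We then prove that for every Lagrangian fibration of a Kähler manifold over a smooth base, the decomposition theorem has a splitting compatible with cup product. No assumption is made on the singular fibres.

## 1. Introduction

Let $h:X\to B$ be a proper map of complex spaces, and put $n=\dim B$ and $X_U=h^{-1}(U)$. Sheaves have rational coefficients unless stated otherwise. For $K\in D^b_c(B)$ put
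$$P_kK={}^p\tau_{\le n+k}K,\qquad \operatorname{gr}_kK={}^p\mathcal H^{n+k}(K)[-n-k].$$
A *comparison* from $h_X:X\to B_X$ to $h_Y:Y\to B_Y$ is a pair of continuous maps $f:X\to Y$ and $a:B_X\to B_Y$ with $h_Yf=ah_X$.

### 1.1. Previous results

**Compatibility.** Wang–Wang–Yu [WWY] consider algebraic comparisons that are equivariant for homomorphisms $G_X\leftarrow Q\to a^*G_Y$ of smooth commutative groups. They assume that the bases are smooth, that $X$ and $Y$ are rationally smooth, that both maps are projective with fibre dimension equal to base dimension, and that $(X,G_X,B_X)$ is a weak abelian fibration. Under a rank inequality, they prove that pullback sends $a^*P_kRh_{Y*}\mathbb Q$ to $P_kRh_{X*}\mathbb Q$.

**Multiplicative filtrations.** Applied to the diagonal, their theorem shows that cup product sends $P_i\otimes P_j$ to $P_{i+j}$. Maulik–Shen–Yin [MSY] had proved this for dualizable abelian fibrations by Fourier transforms; see [SL, Pr, To] for further cases. Ghosh [Gh] proved $c_k(X)\in P_k$ for compactified Jacobian fibrations.

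**Multiplicative splittings.** It is stronger to ask that the filtration have a multiplicative splitting. This is known for abelian schemes [DM] and for Beauville–Mukai systems of irreducible curve classes [BMSY]. On global cohomology it is known for projective hyperkähler manifolds [SY], and it follows from $P=W$ for Hitchin systems [MS, HMMS, Su]. It fails for some non-Lagrangian compactified Jacobian fibrations [BMSY].

The recent preprint [DQ] obtains multiplicative decompositions by deformation quantization. I have seen only excerpts of it. They concern fibrations with a dual fibration and a Fourier–Mukai kernel, such as Lagrangian compactified Jacobians.

### 1.2. New results

**Definition 1.1.** A complex $K\in D^b_c(B)$ has *type $g$* if:

- **(N1)** $K\cong\bigoplus_k\operatorname{gr}_kK$, and $\operatorname{gr}_kK\cong(\operatorname{gr}_{2g-k}K)[2g-2k]$ for all $k$;
- **(N2)** the stalks of $K$ lie in degrees $\le 2g$, and its costalks at points lie in degrees $\ge 2n$.

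For example, let $h$ be projective, let $X$ have pure dimension $n+g$, and put $\mathcal I_X=\mathrm{IC}_X[-\dim X]$. Then $Rh_*\mathcal I_X$ satisfies (N1) by [BBD], and the two halves of (N2) are Verdier dual. Condition (N2) is the cohomological bound in the definition of a Ngô fibration [DFFM]. It is automatic if $X$ is rationally smooth and the fibres have dimension at most $g$.

**Definition 1.2.** A *local circle action* on $h$ is a sheaf of sets $\Lambda$ on $B$, together with a continuous action of $S^1=\mathbb R/\mathbb Z$ on $X_U$ over $U$ for each $\lambda\in\Lambda(U)$. These actions must commute with one another and be compatible with restriction. The *rank* $\rho(b)$ is the largest number of germs in $\Lambda_b$ whose orbits through each $x\in X_b$ are linearly independent in $H_1(X_b,\mathbb Q)$. We put $\rho(b)=\infty$ if $X_b$ is empty.

A comparison is *equivariant* if we are given a map $v:\Lambda_X\to a^{-1}\Lambda_Y$ such that $f$ intertwines the actions of $\lambda$ and $v(\lambda)$. Equivariant complexes are defined in §2.1. They include the constant sheaf.

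**Theorem A.** *Let $(f,a)$ be an equivariant comparison. Let $\mathcal F$ and $\mathcal G$ be equivariant complexes on $X$ and $Y$ such that $K_X=Rh_{X*}\mathcal F$ and $K_Y=Rh_{Y*}\mathcal G$ have types $g_X$ and $g_Y$. Suppose that for some integer $e$ and some analytic stratification of $B_X$,*
$$\rho(b)\ge 2(g_X-n_X+\dim S)-e\qquad\text{for every stratum }S\text{ and every }b\in S.\tag{1}$$
*Then, for every equivariant morphism $f^*\mathcal G\to\mathcal F[m]$ and every $k$, the induced map $a^*P_kK_Y\to K_X[m]$ factors through*
$$\big(P_{k+\lfloor (m+e)/2\rfloor}K_X\big)[m].$$

Here is the algebraic case. For $Z=X,Y$, let $h_Z$ be a projective morphism of varieties, with $Z$ of pure dimension $n_Z+g_Z$ and $K_Z=Rh_{Z*}\mathcal I_Z$ of type $g_Z$. Let $(f,a)$ be algebraic and equivariant for $G_X\leftarrow Q\to a^*G_Y$. The groups are smooth separated commutative group spaces of finite type with connected fibres, and $G_X$ acts with affine stabilizers. Write $\operatorname{Ab}$ for the abelian quotient and put $r(b)=\dim\operatorname{im}(\operatorname{Ab}Q_b\to\operatorname{Ab}G_{X,b})$.

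**Corollary 1.3.** *Suppose that $\dim\{b:r(b)\le c\}\le c+n_X-g_X+\epsilon$ for all $c\ge0$.*

1. *Every $Q$-equivariant morphism $f^*\mathcal I_Y\to\mathcal I_X[m]$ raises the perverse index by at most $\lfloor m/2\rfloor+\epsilon$. If $Y$ is rationally smooth, this applies to the natural pullback.*
2. *If $\epsilon=0$ and $X$ is rationally smooth, cup product sends $P_iK_X\otimes P_jK_X$ to $P_{i+j}K_X$. If moreover $X$ is smooth, then $c_k(X)\in P_kH^{2k}(X)$.*

The main theorem of [WWY] is the case of (1) in which $X,Y$ are rationally smooth, the bases are smooth, $g_Z=n_Z$ and $m=0$. Part (2) covers $\delta$-regular fibrations of every relative dimension. No polarizability hypothesis is needed.

A *Lagrangian fibration* will mean a proper surjective holomorphic map $h:X\to B$ with connected fibres, where $B$ is a connected complex manifold, $X$ is a Kähler manifold with a closed holomorphic symplectic form $\sigma$, and the smooth fibres are Lagrangian. Neither space need be compact or algebraic.

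**Theorem B.** *For every Lagrangian fibration there is a decomposition*
$$Rh_*\mathbb Q_X=\bigoplus_{k=0}^{2n}K_k,\qquad K_k\cong\operatorname{gr}_kRh_*\mathbb Q_X,$$
*in $D^b_c(B,\mathbb Q)$ such that cup product sends $K_i\otimes K_j$ to $K_{i+j}$, and $c_k(X)\in H^{2k}(B,K_k)$ for all $k$.*

*In particular, the rings $H^*(X,\mathbb Q)$ and $H^*(X_b,\mathbb Q)$, for every $b\in B$, are isomorphic to their associated graded rings for the perverse filtration.*

For smooth Hitchin systems, this strengthens the multiplicativity theorem of [WWY] from a filtration to a grading. Our statements concern sheaves; we do not prove Chow-motivic versions.

### 1.3. Sources of the methods

Combining Ngô's freeness phenomenon [Ng] with stalk and costalk bounds to kill obstructions is the idea of [WWY]. We carry it out in an explicit Cartan complex, and we obtain freeness from a Clifford relation.

For Theorem B we construct a formal twistor deformation of $X$, in the spirit of Kaledin [Ka]. We then show that its Hodge filtration is opposite to the perverse filtration, as a filtration of complexes of sheaves on $B$. This is suggested by $P=W$ and by [HLSY]. The main external input is Schnell's $\mathfrak{sl}_3$ theorem [Sch].

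## 2. Chain models

### 2.1. Equivariant complexes

Let $W$ range over second countable locally compact Hausdorff spaces. For a map $w:W\to B$, let $\mathbb T(W)$ be the group of sections of $w^{-1}\mathbb Z[\Lambda]\otimes_{\mathbb Z}C^0_W(S^1)$. Such a section is locally a finite sum $\sum\lambda_j\otimes s_j$ with $s_j:W\to S^1$ continuous. Hence $\mathbb T(W)$ acts on the lifts $W\to X$ of $w$.

The site $[X/\Lambda]$ has as objects the pairs $(W,x:W\to X)$. A morphism $(W,x)\to(W',x')$ is a pair $(\psi:W\to W',\ \tau\in\mathbb T(W))$ with $x'\psi=\tau\cdot x$. Coverings are open coverings.

An *equivariant complex* is an object $\mathcal F\in D^+([X/\Lambda])$ for which all the maps $\psi^{-1}(\mathcal F|_{W'})\to\mathcal F|_W$ are quasi-isomorphisms. Equivariant morphisms are morphisms in this derived category. For an equivariant comparison, $f^*$ is restriction along $(W,x)\mapsto(W,fx)$.

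If the circles act through homomorphisms to a commutative group $Q\to B$, then $[X/\Lambda]$ maps to the stack $[X/Q]$. Thus $Q$-equivariant complexes and morphisms are equivariant in our sense.

### 2.2. Strict operators

A *$\Lambda$-complex* is a complex $M$ of sheaves on $B$ with operators $\xi_\lambda$ of degree $-1$ on $M|_U$, one for each $\lambda\in\Lambda(U)$. They must be compatible with restriction and satisfy
$$d\xi_\lambda+\xi_\lambda d=0,\qquad \xi_\lambda\xi_{\lambda'}+\xi_{\lambda'}\xi_\lambda=0 .$$

**Lemma 2.1.** *In the situation of Theorem A, $K_X$ and $K_Y$ are represented by bounded $\Lambda$-complexes $M_X$ and $M_Y$ with the following properties.*

1. *The induced map $\beta:a^*K_Y\to K_X[m]$ is represented by a chain map $a^{-1}M_Y\to M_X$ of degree $m$ that commutes with all $\xi_\lambda$ in the graded sense.*
2. *If $\theta\in H^1(X_U,\mathbb Q)$ has the constant value $c$ on the orbits of $\lambda$, then $\xi_\lambda\theta+\theta\xi_\lambda=\pm c$ in $\operatorname{End}(K_X|_U)$. The sign is universal.*

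*Proof.* Represent $\mathcal F$ by a bounded below complex of injectives, and put $M_q(U)=\mathcal F(X_U\times\Delta^q,\mathrm{pr})$. Injective sheaves restrict to flabby sheaves on each $W$. By homotopy invariance, each $M_q$ represents $K_X$, and all maps in the simplicial object $M_\bullet$ are quasi-isomorphisms. So the direct-sum total complex $M$ of its normalized chains also represents $K_X$.

The simplicial abelian group $\mathbb Z[\Lambda(U)]\otimes C^0(\Delta^\bullet,S^1)$ acts on $M_\bullet|_U$. An element $\tau$ acts through the automorphism $\big((x,s)\mapsto(\tau(s)x,s),\ \tau\big)$ of $X_U\times\Delta^q$ in the site. Under the shuffle product, the normalized chains on this simplicial group form a graded commutative dg algebra acting on $M|_U$. The simplex $\lambda\otimes([0,1]\to\mathbb R/\mathbb Z)$ is a $1$-cycle. We define $\xi_\lambda$ to be its action.

Make the same construction for $\mathcal G$. Since $\mathcal F$ is injective, the morphism $f^*\mathcal G\to\mathcal F[m]$ is represented by a chain map, and (1) follows by naturality. The operators $\xi_\lambda$ preserve the ordinary truncations $\tau_{\le N}$. We may therefore pass to bounded subquotients $\tau_{\le N}/\tau_{\le N'}$, with the two ranges differing by $m$.

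For (2), let $M^Z$ denote the same construction for $X\times Z$. The operator $\xi_\lambda$ is the composite
$$M\xrightarrow{\ \mathrm{act}^*\ }M^{S^1}\longrightarrow M^{[0,1]}\longrightarrow M[-1].$$
The last map is the prism operator. It is a homotopy between the two restrictions $M^{[0,1]}\to M$, and it vanishes on sections pulled back from $X$. By Mayer–Vietoris, $M^{S^1}$ is the homotopy equalizer of these restrictions. So the last two arrows give, up to sign, the Künneth projection $K_X\otimes H^*(S^1)\to K_X[-1]$. Now (2) follows from $\mathrm{act}^*\theta=\theta\otimes1+c\otimes[ds]$. ∎

Flabby sheaves of $\mathbb Q$-vector spaces are injective. Since $B$ has finite flabby dimension, a truncated Godement resolution $\mathrm{Go}$ gives bounded flabby resolutions. It is an exact functor and commutes with restriction to open sets, so it preserves $\Lambda$-complexes.

**Lemma 2.2.** *Let $M$ be a bounded flabby $\Lambda$-complex representing $K\in D^b_c(B)$. Then $M$ is connected, by quasi-isomorphisms of bounded flabby $\Lambda$-complexes, to a complex $M'$ with a finite increasing filtration $P$ such that:*

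- *$P_iM'\to M'$ represents $P_iK\to K$;*
- *the graded pieces are flabby;*
- *$\xi_\lambda P_i\subset P_{i-1}$ for all $\lambda$.*

*Proof.* Choose a Whitney stratification adapted to $K$. Let $s_l$ be the inclusion of the union of the strata of dimension $l$. For a bounded flabby complex $N$ put
$$T_{i,l}N=\mathrm{Go}\ \mathrm{Cone}\big(s_{l!}\,\tau_{\le n+i-l}\,s_l^!N\to N\big),\qquad T_i=T_{i,0}\circ\dots\circ T_{i,n}.$$
Here $s_l^!$ is the underived functor of sections with support.

The step $T_{i,l}$ replaces $s_l^!N$ by $\tau_{>n+i-l}s_l^!N$, and does not change $s_{l'}^!N$ for $l'>l$. Its fibre lies in ${}^pD^{\le n+i}$. Therefore $M\to T_iM$ represents $K\to{}^p\tau_{>n+i}K$.

There are natural inclusions $T_iM\subset T_{i+1}M$, and they are equalities for $|i|\gg0$. The complex $T_\infty M$ is acyclic, and $M\to T_{-\infty}M$ is a quasi-isomorphism. By functoriality, $T_\infty M$ is a $\Lambda$-complex. A chain map of degree $-1$ sends $\tau_{\le j}$ into $\tau_{\le j-1}$, so $\xi_\lambda T_iM\subset T_{i-1}M$.

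Put $P_iM'=(T_iM/T_{-\infty}M)[-1]$ and $M'=P_\infty M'$. Both $M$ and $M'$ receive a quasi-isomorphism from $\mathrm{Cone}(M\to T_\infty M)[-1]$. ∎

## 3. Proof of Theorem A

Write $B=B_X$, $n=n_X$ and $g=g_X$. Refine the stratification to a Whitney stratification adapted to $K_X$. This preserves (1).

**Step 1: degree bounds.** Apply (N2) to the summand $\operatorname{gr}_{2g_Y-i}K_Y$ and use (N1). This gives
$$\operatorname{gr}_iK_Y\in D^{\le2i}.\tag{2}$$
In the same way, the point costalks of $\operatorname{gr}_jK_X$ lie in degrees $\ge 2n-2g+2j$. On a stratum $s:S\to B$, the point costalk is the stalk of $s^!$ shifted by $[-2\dim S]$. Hence
$$s^!\operatorname{gr}_jK_X\in D^{\ge 2j-2(g-n+\dim S)}.\tag{3}$$

**Step 2: the Cartan complex.** Let $\alpha=(U_\alpha,\lambda_\alpha)$ run through all local sections of $\Lambda_X$, and write $\xi_\alpha=\xi_{\lambda_\alpha}$. Let $u_\alpha$ be commuting variables of degree $2$. For a monomial $u^\nu$ of polynomial degree $|\nu|$, let $U_\nu$ be the intersection of the $U_\alpha$ that occur in it, with $U_0=B$.

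For bounded $\Lambda_X$-complexes $A$ and $C$, with $C$ flabby, put
$$\mathbf H(A,C)=\prod_\nu\operatorname{Hom}^\bullet(A|_{U_\nu},C|_{U_\nu})\,u^\nu ,$$
with differential $\psi\mapsto[d,\psi]+\sum_\alpha u_\alpha[\xi_\alpha,\psi]$. The coefficient of each monomial is a finite sum, and the differential squares to zero.

In each total degree, $|\nu|$ is bounded. Filtering by $|\nu|$ therefore shows that $\mathbf H$ preserves quasi-isomorphisms in both variables. Taking the constant term is a chain map $\mathbf H(A,C)\to R\operatorname{Hom}(A,C)$.

Let $C$ be the filtered model of $K_X$ from Lemma 2.2. Let $A$ be the inverse image under $a$ of the filtered model of $K_Y$. The chain map of Lemma 2.1(1) is a cocycle in the Cartan complex. By the invariance just noted, $\beta$ lifts to $H^m\mathbf H(A,C)$.

Define subcomplexes
$$W_w=\Big\{\sum\psi_\nu u^\nu:\ \psi_\nu(P_iA)\subset P_{i+w-|\nu|}C\ \text{ for all } i,\nu\Big\}.$$
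They exhaust $\mathbf H(A,C)$. We will prove that
$$H^m(W_w/W_{w-1})=0\qquad\text{if }m<2w-e.\tag{4}$$
Given (4), descending induction on $w$ lifts $\beta$ to a cocycle in $W_{\lfloor(m+e)/2\rfloor}$. Its constant term is a filtered chain map representing $\beta$, which proves the theorem.

**Step 3: reduction to a local bound.** The graded pieces of $C$ are injective, so
$$W_w/W_{w-1}=\prod_{\nu}\bigoplus_i\operatorname{Hom}^\bullet\big(\operatorname{gr}_iA|_{U_\nu},\operatorname{gr}_{i+w-|\nu|}C|_{U_\nu}\big)u^\nu .$$
Precomposition with $\xi_\alpha$ raises $i$ by one. So this complex has a finite filtration with quotients $\operatorname{Hom}^\bullet(\operatorname{gr}_iA,\mathcal C_{i+w})$. Here $\mathcal C_j$ is the bounded flabby complex
$$\mathcal C_j(U)=\prod_\nu\Gamma(U\cap U_\nu,\operatorname{gr}_{j-|\nu|}C)\,u^\nu,$$
with differential $d+\sum u_\alpha\xi_\alpha$.

By (2), it suffices to prove that $\mathcal C_j\in D^{\ge2j-e}$. Filtering $B$ by the dimension of strata, it suffices to prove that $s^!\mathcal C_j\in D^{\ge 2j-e}$ for every stratum $s:S\to B$.

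**Step 4: freeness.** Fix $b\in S$. If $X_b$ is empty, then $\mathcal C_j$ is acyclic near $b$. Otherwise choose $\rho=\rho(b)$ germs $\lambda_1,\dots,\lambda_\rho$ as in Definition 1.2.

Working on each connected component of $X_b$, choose classes $\theta_1,\dots,\theta_\rho\in H^1(X_b,\mathbb Q)$ dual to their orbits. Since $h$ is proper, these classes extend to $X_U$ for a small neighbourhood $U$ of $b$, and remain dual to the orbits there. After a change of sign, Lemma 2.1(2) gives
$$\xi_k\theta_l+\theta_l\xi_k=\delta_{kl},\qquad \theta_k\theta_l+\theta_l\theta_k=0,\qquad\xi_k\xi_l+\xi_l\xi_k=0$$
on $K_X|_U$. These relations pass to the sum of the perverse cohomology sheaves.

They are the relations of the matrix algebra $\operatorname{End}(\bigwedge\mathbb Q^\rho)$. Every module over that algebra is free over $\bigwedge(\xi_1,\dots,\xi_\rho)$. Hence, for each $b'\in S\cap U$, the space
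$$\mathsf V=\bigoplus_{j,l}\mathcal H^l(s^!\operatorname{gr}_jC)_{b'}$$
is free over $\bigwedge(\xi_1,\dots,\xi_\rho)$. Each $\xi_k$ lowers both $j$ and $l$ by one.

Let $\mathcal C_j^\circ$ be the complex on $U$ defined like $\mathcal C_j$, but using only the variables $u_1,\dots,u_\rho$ attached to the sections $(U,\lambda_k)$. Filter $(s^!\mathcal C^\circ_j)_{b'}$ by polynomial degree. Summed over $j$, the first page of the spectral sequence is $\mathsf V[u_1,\dots,u_\rho]$ with differential $\sum u_k\xi_k$. By freeness, the second page is $\xi_1\cdots\xi_\rho\mathsf V$, placed in polynomial degree zero.

A nonzero element of this space of bidegree $(j,l)$ comes from bidegree $(j+\rho,l+\rho)$. By (3),
$$l+\rho\ge2(j+\rho)-2(g-n+\dim S).$$
By (1) this gives $l\ge 2j-e$. Thus $s^!\mathcal C^\circ_j\in D^{\ge2j-e}$ on $S\cap U$, for all $j$.

**Step 5: the other variables.** Shrink $U$ so that $S\cap U$ is closed in $U$. For an open set $U'\subset U$, filter $\Gamma_S(U',\mathcal C_j)$ by the degree in the variables other than $u_1,\dots,u_\rho$. This filtration is finite. Its quotients are products of complexes
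$$\Gamma_S\big(U'\cap U_\nu,\ \mathcal C^\circ_{j-|\nu|}\big)[-2|\nu|].$$
By Step 4, each of these has cohomology in degrees $\ge 2(j-|\nu|)-e+2|\nu|=2j-e$. Hence $s^!\mathcal C_j\in D^{\ge2j-e}$. This proves (4) and Theorem A. ∎

**Corollary 3.1.** *Suppose that $K=Rh_*\mathbb Q_X$ has type $g$, that $K\boxtimes K$ has type $2g$, and that $h$ has a local circle action satisfying (1) with $e=0$. Then cup product sends $P_iK\otimes P_jK$ to $P_{i+j}K$. If $X$ is a manifold and the circles act by biholomorphisms, then $c_k(X)\in P_kH^{2k}(X)$.*

*Proof.* Give $X\times X$ the sheaf $\mathrm{pr}_1^{-1}\Lambda\times\mathrm{pr}_2^{-1}\Lambda$, where a pair acts on the two factors simultaneously. The diagonal is equivariant for $v(\lambda)=(\lambda,\lambda)$. The map $P_iK\boxtimes P_jK\to K\boxtimes K$ factors through $P_{i+j}(K\boxtimes K)$. Theorem A with $m=0$ gives the first claim.

For the second, the circles act on $T_X$ by their differentials, so $T_X$ is a complex vector bundle on $[X/\Lambda]$. Its Chern class is an equivariant morphism $\mathbb Q\to\mathbb Q[2k]$. Apply Theorem A to the identity comparison, and evaluate on $1\in H^0(B,P_0K)$. ∎

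*Proof of Corollary 1.3.* For a smooth commutative group $G\to B$, let $\Lambda_G$ be the sheaf of sections of the kernel of $\exp:\operatorname{Lie}G\to G^{\rm an}$. The exponential is a local isomorphism, so this kernel is étale over $B$. Thus $\Lambda_G$ has stalks $H_1(G_b,\mathbb Z)$, is functorial in $G$, and commutes with base change. A section $\lambda$ acts through $s\mapsto\exp(s\lambda)$. Take $\Lambda_X=\Lambda_Q$ and $\Lambda_Y=\Lambda_{G_Y}$.

We claim that $\rho(b)\ge2r(b)$. Choose $2r(b)$ germs with independent images in $H_1(\operatorname{Ab}G_{X,b},\mathbb Q)$. Each connected component of $X_b$ contains a closed $G_{X,b}$-orbit $O$. Since stabilizers are affine, $O$ is an abelian variety isogenous to $\operatorname{Ab}G_{X,b}$. So the chosen loops are independent in $H_1(O,\mathbb Q)$.

Let $\omega\in H^2(X_b,\mathbb Q)$ be ample. For $\gamma\in H_1(G_{X,b},\mathbb Q)$, the slant product of $\mathrm{act}^*\omega$ with $\gamma$ is a class in $H^1(X_b,\mathbb Q)$. Its restriction to $O$ is the contraction of the nondegenerate form $\omega|_O$ with $\gamma$. Hence $H^1(X_b,\mathbb Q)\to H^1(O,\mathbb Q)$ is surjective. Dually, $H_1(O,\mathbb Q)\to H_1(X_b,\mathbb Q)$ is injective, which proves the claim.

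On a stratum where $r$ is constant we have $\dim S\le r+n_X-g_X+\epsilon$. So (1) holds with $e=2\epsilon$. Apply Theorem A and Corollary 3.1. The natural map $\mathbb Q_X\to\mathcal I_X$ is equivariant, because it is defined on $[X/Q]$. ∎

## 4. Lagrangian fibrations to first order

From now on $h$ is a Lagrangian fibration, $K=Rh_*\mathbb Q_X$, and $\omega$ is a Kähler form on $X$. Let $B^\circ\subset B$ be the locus of smooth fibres. We write $\mathcal A^{p,q}$ for smooth forms on $X$, and $F^p=\bigoplus_{k\ge p}\mathcal A^{k,\bullet}$.

### 4.1. Results that we use

All fibres have dimension $n$ [Ma]. The decomposition and relative hard Lefschetz theorems hold for $h$, by work of Saito and Mochizuki; see [Sch, §1]. So $K$ has type $n$, and likewise $K\boxtimes K$ has type $2n$. We also use the following two statements. Our indices are those of [Sch, §1] increased by $n$.

**(S1) Saito's decomposition.** In the filtered derived category,
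$$Rh_*(\Omega_X^\bullet,F)\cong\bigoplus_{i=0}^{2n}(C_i,F).$$
Here $C_i$ is the shifted de Rham complex of a Hodge module, and it represents $\operatorname{gr}_iK\otimes\mathbb C$. The summand $C_0$ is $(\Omega^\bullet_B,F)$, included by $h^*$. For $U\subset B$ open, we obtain a bigrading
$$H:=\bigoplus_{k,q}H^q(X_U,\Omega^k_X)=\bigoplus_{i,k}H_{i,k},\qquad H_{i,k}=H^*(U,\operatorname{gr}_F^kC_i).$$
We also write $i$ and $k$ for the two grading operators.

**(S2) Schnell's theorem.** The operators $L=\omega\wedge$ and $\Sigma=\sigma\wedge$ raise $i$ by at most $2$ and at most $1$, respectively. Let $L_0$ and $\Sigma_0$ be their components of bidegrees $(2,1)$ and $(1,2)$. These belong to $\mathfrak{sl}_2$-triples $(L_0,\,i-n,\,L_0')$ and $(\Sigma_0,\,k-n,\,\Sigma_0')$, where $L_0'$ and $\Sigma_0'$ have the opposite bidegrees. Moreover
$$[L_0,\Sigma_0]=[L_0',\Sigma_0']=0 .$$

### 4.2. Transversality

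In local coordinates write $\sigma=\frac12\sum\sigma_{ab}\,dx^a\wedge dx^b$, and let $(\pi^{ab})=(\sigma_{ab})^{-1}$. Put
$$\kappa=\sum\pi^{ab}\,(\iota_{\partial_a}\omega)\otimes\partial_b\in\mathcal A^{0,1}(T_X).$$
This form is $\bar\partial$-closed. For $\phi=\sum\phi^b\otimes\partial_b\in\mathcal A^{0,1}(T_X)$, the contraction $\iota_\phi=\sum\phi^b\wedge\iota_{\partial_b}$ is a derivation of bidegree $(-1,1)$. Let $N$ be the operator induced by $\iota_\kappa$ on $H$.

**Proposition 4.1.** *For every $p$, the following composite is an isomorphism:*
$$\bigoplus_{i\le p}H_{i,\bullet}\hookrightarrow H\xrightarrow{\ e^N\ }H\twoheadrightarrow\bigoplus_{k\le p}H_{\bullet,k}.$$

*Proof.* Let $\Pi$ be contraction with the Poisson bivector $\pi$, normalized by $[\Sigma,\Pi]=k-n$. Since $\iota_{\partial_a}\iota_{\partial_b}\omega=0$, we have $[\Pi,L]=\pm N$.

Every $\mathfrak{sl}_2$-module below has finitely many weights, so it is a sum of finite-dimensional modules. In particular, $\operatorname{ad}\Sigma_0$ is injective on endomorphisms of $H$ that lower $k$ by $2$.

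Suppose the top component of $\Pi$ had $i$-degree greater than $-1$. By $[\Sigma,\Pi]=k-n$ it would commute with $\Sigma_0$, so it would be zero. Thus $\Pi$ lowers $i$ by at least one. The same identity and the same injectivity show that its component of $i$-degree $-1$ is $\Sigma_0'$.

It follows that $\pm N$ is the sum of $N_0=[\Sigma_0',L_0]$, of bidegree $(1,-1)$, and terms that lower $i+k$. Filtering source and target by $i+k$, we may replace $N$ by $\pm N_0$.

Put $N_0'=[L_0',\Sigma_0]$. By (S2), $[N_0,L_0']=\Sigma_0'$ and $[N_0,\Sigma_0]=-L_0$. Hence
$$[N_0,N_0']=[\Sigma_0',\Sigma_0]-[L_0',L_0]=i-k .$$
So $(N_0,\,i-k,\,N_0')$ is an $\mathfrak{sl}_2$-triple, and it preserves $i+k$.

Fix the value $i+k=l$ and put $c=2p-l$. The source is the sum of the weight spaces of weight $\le c$. The kernel of the projection is the sum of those of weight $<-c$. The lower triangular subgroup $\mathsf B^-\subset SL_2$ preserves both subspaces. The Weyl element $\mathsf w$ carries the first to a complement of the second. Since $e^{\pm N_0}\in\mathsf B^-\mathsf w\,\mathsf B^-$, so does $e^{\pm N_0}$. ∎

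For $\alpha\in\Omega^j(U)$ put $\mathsf m(\alpha)=\iota_\kappa^j(h^*\alpha)/j!\in\mathcal A^{0,j}(X_U)$. The map $\mathsf m$ is multiplicative. For $U$ Stein, the case $p=0$ of the proposition is Matsushita's theorem [Ma] in the explicit form
$$\mathsf m:\Omega^j(U)\xrightarrow{\ \sim\ }H^j(X_U,\mathcal O).\tag{5}$$

### 4.3. Circle actions

For $\eta\in\Omega^1(U)$, let $V_\eta=\sum\pi^{ab}(h^*\eta)_a\partial_b$. Then $\mathsf m(\eta)=-\iota_{V_\eta}\omega$. The vector fields $V_\eta$ commute and are tangent to the fibres. They are complete because $h$ is proper, so they integrate to an action of $T^*B$ on $X$.

Over $B^\circ$ the stabilizers form a local system of lattices $\Gamma\subset T^*B^\circ$, with $\Gamma_b=H_1(X_b,\mathbb Z)$. Let $\Lambda(U)$ be the set of $\eta\in\Omega^1(U)$ that lie in $\Gamma$ over $U^\circ=U\cap B^\circ$. By density, such an $\eta$ acts trivially on $X_U$. So $s\mapsto s\eta$ is a circle action by biholomorphisms.

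The next proposition is a form of $\delta$-regularity. Compare [Ki, MGA] for related statements.

**Proposition 4.2.** *This local circle action satisfies (1) with $g=n$ and $e=0$. Hence Corollary 3.1 applies to every Lagrangian fibration.*

*Proof.* Fix $b\in B$ and a small ball $U$ around $b$ with $H^1(X_U)=H^1(X_b)$. For $\theta\in H^1(X_U,\mathbb R)$, formula (5) gives a unique $\eta_\theta\in\Omega^1(U)$ with
$$[\iota_{V_{\eta_\theta}}\omega]=[\theta^{0,1}]\quad\text{in }H^1(X_U,\mathcal O).$$
Over $U^\circ$, the form $\eta_\theta$ is the section of $\Gamma\otimes\mathbb R$ corresponding to $\theta$ under the isomorphism $[\omega]:\Gamma\otimes\mathbb R\to R^1h_*\mathbb R$.

By the decomposition theorem, $H^1(X_U,\mathbb R)\to H^0(U^\circ,R^1h_*\mathbb R)$ is surjective. So every section of $\Gamma$ over $U^\circ$ is some $\eta_\theta$, and therefore extends to $U$. These sections span $H^0(U^\circ,\Gamma\otimes\mathbb R)$. Hence every $\eta_\theta$ lies in the real span of $\Lambda(U)$.

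Let $O\subset X_b$ be a minimal nonempty closed analytic subset invariant under $T_b^*B$. By minimality, $O$ is a connected manifold, and each $V_\eta$ vanishes on $O$ either everywhere or nowhere. Let $r$ be the rank of $dh$ at a point of $O$. We show that $\rho(b)\ge2r$. We may assume that $l=\dim O>0$.

A holomorphic vector field $V$ on a compact Kähler manifold has a zero if $\iota_V\omega$ is $\bar\partial$-exact [LS, Theorem 1]. So the map $T_b^*B\to H^1(O,\mathcal O)$, $\eta\mapsto[\iota_{V_\eta}\omega]$, has rank at least $r$.

We now use mixed Hodge theory for compact Kähler spaces [De, Fu]. The image $E$ of $H^1(X_b,\mathbb R)\to H^1(O,\mathbb R)$ is a Hodge substructure. The restriction $H^1(X_U,\mathcal O)\to H^1(O,\mathcal O)$ factors through the $\mathcal O$-cohomology of a simplicial resolution of $X_b$, which is $\operatorname{gr}_F^0H^1(X_b,\mathbb C)$. So its image lies in $E^{0,1}$, and $\dim E\ge2r$.

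Let $\theta,\theta'\in H^1(X_U,\mathbb R)$ have harmonic representatives $\vartheta,\vartheta'$ on $O$. Put $w=V_{\eta_\theta}+\overline{V_{\eta_\theta}}$. The function $\vartheta'(w)$ is constant. It equals the value of $\theta'$ on the orbit class of $\eta_\theta$, where orbit classes are extended $\mathbb R$-linearly from $\Lambda(U)$.

On $O$ we have $\iota_w\omega=\vartheta+\bar\partial\chi+\partial\bar\chi$ for some function $\chi$. Therefore
$$\vartheta'(w)\int_O\omega^l=l\int_O\vartheta'\wedge\iota_w\omega\wedge\omega^{l-1}=l\int_O\vartheta'\wedge\vartheta\wedge\omega^{l-1}.$$
By the Hodge–Riemann relations, the last pairing is nondegenerate on $E$. So the orbit classes span a subspace of $H_1(X_b,\mathbb R)$ of dimension at least $2r$. As $X_b$ is connected, $\rho(b)\ge2r$.

Finally, $Z_c=h(\{x:\operatorname{rank}dh_x\le c\})$ is a closed analytic set of dimension at most $c$, by the theorems of Remmert and Sard. Choose a stratification adapted to all the $Z_c$. Since $b\in Z_r$, the stratum $S$ through $b$ has $\dim S\le r$. Hence $\rho(b)\ge2\dim S$. ∎

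## 5. A formal twistor deformation

Since $X$ need not be compact, we cannot appeal to the usual unobstructedness theorems.

**Proposition 5.1.** *After replacing $\sigma$ by $\sigma-h^*\alpha$ for a closed holomorphic $2$-form $\alpha$ on $B$, there is a series*
$$\phi=t\phi_1+t^2\phi_2+\cdots\in\mathcal A^{0,1}(X,T_X)[[t]],\qquad\bar\partial\phi+\tfrac12[\phi,\phi]=0,$$
*such that $\phi_1-\kappa$ is $\bar\partial$-exact locally on $B$.*

*Proof.* The bracket $\{y,y'\}=\sum\pi^{ab}\partial_ay\wedge\partial_by'$ makes $(\mathcal A^{0,\bullet},\bar\partial)$ a dg Lie algebra. The map
$$y\mapsto\mathrm{Ham}(y)=\sum\pi^{ab}\partial_ay\otimes\partial_b$$
is a morphism to the Kodaira–Spencer dg Lie algebra $\mathcal A^{0,\bullet}(T_X)$.

Locally on $X$, write $\omega=\partial\gamma$ with $\gamma$ a $\bar\partial$-closed $(0,1)$-form. Then $\partial_a\gamma=\iota_{\partial_a}\omega$. So $\kappa=\mathrm{Ham}(\gamma)$, and
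$$D=\{\gamma,\cdot\},\qquad q=\tfrac12\{\gamma,\gamma\}=\tfrac12\sum\pi^{ab}\,\iota_{\partial_a}\omega\wedge\iota_{\partial_b}\omega$$
are globally defined. The operator $D$ is a derivation of the wedge product and anticommutes with $\bar\partial$. We have $\bar\partial q=0$. The Jacobi identity gives $Dq=0$ and $D^2=\{q,\cdot\}$.

**Step 1: under (5), $D$ is the de Rham differential of $U$.** For a holomorphic function $z$ on $U$ we have $Dz=\mathsf m(dz)$. Since $D$ is a derivation, it remains to show that $D^2z=-\{z,q\}$ is $\bar\partial$-exact.

The operator $\{z,\cdot\}$ is the Lie derivative along $V_{dz}$. It acts $\mathcal O_B$-linearly on the locally free sheaf $R^2h_*\mathcal O_X$. It acts by zero over $B^\circ$, because translations act trivially on the cohomology of a torus. So it acts by zero everywhere.

By the holomorphic Poincaré lemma, for a ball $U$,
$$\big(H^\bullet(X_U,\mathcal O),D\big)\ \text{ is a resolution of }\mathbb C.\tag{6}$$

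**Step 2: normalizing $\sigma$.** The section $[q]$ of $R^2h_*\mathcal O_X$ equals $\mathsf m(\alpha)$ for a unique $\alpha\in\Omega^2(B)$. This form is closed, since $Dq=0$.

Write $\alpha=\frac12\sum\alpha_{ij}dz^i\wedge dz^j$, and let $A$ be the matrix of $h^*\alpha$. Since $\{z^i,z^j\}=0$, we have $A\pi A=0$. Hence $\sigma-h^*\alpha$ is nondegenerate, with inverse matrix
$$(\pi+\pi A\pi)^{ab}=\pi^{ab}-\sum\alpha_{ij}V_{dz^i}^aV_{dz^j}^b .$$
The map $h$ is Lagrangian for the new form. The fields $V_\eta$ and the map $\mathsf m$ are unchanged, while $q$ becomes $q-\mathsf m(\alpha)$. So we may assume that $q$ is $\bar\partial$-exact on $X_U$ for every ball $U$.

**Step 3: existence over a ball.** For $y\in t^2\mathcal A^{0,1}(X_U)[[t]]$ put
$$R(y)=\bar\partial y+t^2q+tDy+\tfrac12\{y,y\},\qquad\bar\partial_y=\bar\partial+tD+\{y,\cdot\}.$$
Locally, $R(y)$ is the curvature of $t\gamma+y$. So the Bianchi identity $\bar\partial_yR(y)=0$ holds. Call $y$ a *solution* if $R(y)=0$. In that case $t\kappa+\mathrm{Ham}(y)$ satisfies the Maurer–Cartan equation.

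By Step 2 we can arrange that $R(y)\equiv0\bmod t^3$. Suppose that $R(y)=t^lR_l+t^{l+1}R_{l+1}+\cdots$ with $l\ge3$. The Bianchi identity gives $\bar\partial R_l=0$ and $DR_l=-\bar\partial R_{l+1}$. By (6), $R_l=Dx+\bar\partial x'$ with $\bar\partial x=0$. Then
$$R(y-t^{l-1}x-t^lx')\equiv0\bmod t^{l+1},$$
because the new bracket terms have order at least $\min(l+1,2l-2)=l+1$. Iterating gives a solution.

**Step 4: uniqueness over a ball.** The gauge group $\exp(t\mathcal A^{0,0}(X_U)[[t]])$ acts by
$$e^\chi*y=y-\sum_{j\ge0}\frac{(\operatorname{ad}\chi)^j}{(j+1)!}\,\bar\partial_y\chi ,$$
and preserves the equation $R=0$.

Let $y$ and $y'$ be solutions with $y'-y=t^lx_l+t^{l+1}x_{l+1}+\cdots$ and $l\ge2$. Subtract the two equations. Since $2l\ge l+2$, we get $\bar\partial x_l=0$ and $Dx_l=-\bar\partial x_{l+1}$. By (6), $x_l=Dz+\bar\partial z'$ with $z$ holomorphic. The gauge transformation with $\chi=-t^{l-1}z-t^lz'$ makes $y$ agree with $y'$ modulo $t^{l+1}$. Iterating shows that any two solutions are gauge equivalent.

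If $e^\chi$ fixes a solution $y$, then $\bar\partial_y\chi=0$. The leading coefficient $z$ of $\chi$ is then holomorphic, and $Dz$ is $\bar\partial$-exact. By (6), $z$ is constant. Subtracting this term and repeating gives $\chi\in t\mathbb C[[t]]$, so $\mathrm{Ham}(\chi)=0$.

**Step 5: gluing.** Cover $B$ by balls $U_i$, choose solutions $y_i$, and put $\phi^{(i)}=t\kappa+\mathrm{Ham}(y_i)$. Locally on $U_i\cap U_j$, some $e^\chi$ carries $y_j$ to $y_i$. By Step 4, the element $e^{\mathrm{Ham}(\chi)}$ does not depend on the choice of $\chi$. These elements therefore glue to a Čech cocycle $(g_{ij})$ with values in $\exp\big(t\,h_*\mathcal A^{0,0}(T_X)[[t]]\big)$, and $g_{ij}*\phi^{(j)}=\phi^{(i)}$.

The sheaf $h_*\mathcal A^{0,0}(T_X)$ is fine. So we can solve $g_{ij}=g_i^{-1}g_j$ order by order in $t$. The elements $g_i*\phi^{(i)}$ glue to the required $\phi$, since a gauge transformation changes the coefficient of $t$ by a $\bar\partial$-exact form. ∎

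## 6. Proof of Theorem B

The statement of the theorem does not involve $\sigma$. We may therefore fix $\sigma$ and $\phi$ as in Proposition 5.1. Put $\Bbbk=\mathbb C((t))$ and
$$\mathcal E=\big(h_*\mathcal A^\bullet[[t]]\big)\otimes_{\mathbb C[[t]]}\Bbbk .$$
By the Poincaré lemma and the projection formula, this sheaf of dg algebras represents $K_\Bbbk=K\otimes\Bbbk$ with its cup product $\mu$.

### 6.1. The deformed Hodge filtration

The derivation $\mathcal L_\phi=[\iota_\phi,\partial]$ has bidegree $(0,1)$. The Cartan identities and the Maurer–Cartan equation give
$$e^{\iota_\phi}\,d\,e^{-\iota_\phi}=d+\mathcal L_\phi-\iota_{\bar\partial\phi+\frac12[\phi,\phi]}=d+\mathcal L_\phi=:d_\phi .$$
The differential $d_\phi$ preserves $F^p$, and $e^{\iota_\phi}$ is an algebra automorphism. Hence
$$\Phi^p=e^{-\iota_\phi}F^p\mathcal E$$
is a decreasing filtration of $(\mathcal E,d)$ by subcomplexes, and $\Phi^i\wedge\Phi^j\subset\Phi^{i+j}$.

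**Proposition 6.1.** *For every $p$, the composite $P_pK_\Bbbk\to\mathcal E\to\mathcal E/\Phi^{p+1}$ is an isomorphism in $D(B,\Bbbk)$.*

*Proof.* Fix $b\in B$. Let $U$ be a ball around $b$ so small that $\phi_1-\kappa$ is exact on $X_U$ and $H^*(U,P_pK)$ is the stalk cohomology at $b$. Put $E=\mathcal A^\bullet(X_U)$.

Apply $R\Gamma(U,-)$ to (S1). Finitely filtered vector spaces split, so morphisms in their bounded filtered derived category are represented by filtered chain maps. We obtain a map $(C,F)\to(E,F)$ of finitely filtered complexes. It identifies $H^*(C)$ with $H^*(U,P_pK\otimes\mathbb C)$, and $H^*(\operatorname{gr}_FC)$ with $\bigoplus_{i\le p}H_{i,\bullet}$.

For a finitely filtered space $M$, put
$$\mathcal R(M)=\sum_kt^{-k}F^kM[[t]]\subset M((t)).$$
This module is $t$-adically complete and torsion free, and $\mathcal R(M)/t=\operatorname{gr}_FM$.

The operator $\iota_\phi$ is divisible by $t$ and lowers $F$ by one. So it preserves $\mathcal R(E)$ and reduces to $\iota_{\phi_1}$ modulo $t$. Both $d$ and $d_\phi$ preserve $\mathcal R(E)$ and reduce to $\bar\partial$. Consider the chain map
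$$\mathcal R(C)\longrightarrow(\mathcal R(E),d)\xrightarrow{\ e^{\iota_\phi}\ }(\mathcal R(E),d_\phi)\longrightarrow(\mathcal R(E/F^{p+1}),d_\phi).$$
Modulo $t$, it induces on cohomology the isomorphism of Proposition 4.1. Its cone is therefore complete, torsion free, and acyclic modulo $t$. Hence the cone is acyclic.

Inverting $t$ shows that $H^*(U,P_pK)\otimes\Bbbk\to H^*\big(E((t))/\Phi^{p+1}\big)$ is bijective. Passing to the limit over $U$ gives the assertion on the stalk at $b$. ∎

**Lemma 6.2.** *The class $c_p(X)$ comes from $H^{2p}(B,\Phi^p)$.*

*Proof.* Let $\nabla'$ be the $(1,0)$-part of a connection on $T_X$. The operator $\nabla=\nabla'+\bar\partial+[\phi,\cdot]$ satisfies the Leibniz rule for $d_\phi$. The $(0,2)$-part of its curvature is $(\bar\partial+[\phi,\cdot])^2=0$.

So $e^{-\iota_\phi}\circ\nabla$ is an ordinary connection on $T_X$, depending formally on $t$, whose curvature lies in $\Phi^1$. Its $p$-th Chern form lies in $\Phi^p$ and represents $c_p(X)$. ∎

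### 6.2. The splitting over $\Bbbk$

By Proposition 6.1, $K_\Bbbk=P_jK_\Bbbk\oplus\Phi^{j+1}$. Let $\mathsf p_j$ be the projector onto the first summand. Since both filtrations are nested, $\mathsf p_i\mathsf p_j=\mathsf p_{\min(i,j)}$. So the $\mathsf e_j=\mathsf p_j-\mathsf p_{j-1}$, for $0\le j\le2n$, are orthogonal idempotents with sum $1$. Each $\mathsf e_j$ factors through $P_jK_\Bbbk$, and also through $\Phi^j$.

Consider the map $\mu\circ(\mathsf e_i\otimes\mathsf e_j)$. By Proposition 4.2 it factors through $P_{i+j}K_\Bbbk$, so it is fixed by $\mathsf p_{i+j}$. It also factors through $\Phi^{i+j}$, so it is killed by $\mathsf p_{i+j-1}$. Therefore
$$\mathsf e_{i+j}\circ\mu\circ(\mathsf e_i\otimes\mathsf e_j)=\mu\circ(\mathsf e_i\otimes\mathsf e_j).$$
In the same way, Proposition 4.2 and Lemma 6.2 give $\mathsf e_jc_j(X)=c_j(X)$.

### 6.3. Descent to $\mathbb Q$

Fix any isomorphism $K\cong\bigoplus\operatorname{gr}_jK$. Every endomorphism of $K$ or $K_\Bbbk$ is triangular, since $\operatorname{Hom}(\operatorname{gr}_i,\operatorname{gr}_j)=0$ for $j>i$. By §6.2, the endomorphism $\delta=\sum j\,\mathsf e_j$ of $K_\Bbbk$ has the following properties:

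1. its diagonal entry on $\operatorname{gr}_j$ is $j$;
2. $\delta\mu=\mu(\delta\otimes1+1\otimes\delta)$;
3. $\delta c_j(X)=j\,c_j(X)$.

These conditions are affine-linear in $\delta$ and defined over $\mathbb Q$. Choose a $\mathbb Q$-linear map $\ell:\Bbbk\to\mathbb Q$ with $\ell(1)=1$. Then the composite
$$\delta_{\mathbb Q}:K\longrightarrow K\otimes\Bbbk\xrightarrow{\ \delta\ }K\otimes\Bbbk\xrightarrow{1\otimes\ell}K$$
has the same three properties.

A triangular matrix with distinct scalar diagonal entries is conjugate to its diagonal. So $K=\bigoplus K_j$, where $K_j\cong\operatorname{gr}_jK$ and $\delta_{\mathbb Q}$ acts on $K_j$ by $j$. By property 2, the component $K_i\otimes K_j\to K_l$ of $\mu$ is killed by $l-i-j$, so it vanishes unless $l=i+j$. By property 3, $c_j(X)\in H^{2j}(B,K_j)$.

Taking global cohomology and stalks gives the assertions about $H^*(X)$ and $H^*(X_b)$. ∎

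## References

- [BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).
- [BMSY] Y. Bae, D. Maulik, J. Shen, Q. Yin, *On generalized Beauville decompositions*, arXiv:2402.08861.
- [De] P. Deligne, *Théorie de Hodge III*, Publ. Math. IHÉS 44 (1974).
- [DFFM] M. de Cataldo, R. Fringuelli, A. Fernandez Herrero, M. Mauri, *Hitchin fibrations are Ngô fibrations*, preprint.
- [DM] C. Deninger, J. Murre, *Motivic decomposition of abelian schemes and the Fourier transform*, J. reine angew. Math. 422 (1991).
- [DQ] *Multiplicative decomposition theorem via deformation quantizations*, arXiv:2612.10076.
- [Fu] A. Fujiki, *Duality of mixed Hodge structures of algebraic varieties*, Publ. RIMS 16 (1980).
- [Gh] S. Ghosh, *On the perversity of Chern classes for compactified Jacobians*, arXiv:2508.03103.
- [HLSY] A. Harder, Z. Li, J. Shen, Q. Yin, *P=W for Lagrangian fibrations and degenerations of hyper-Kähler manifolds*, Forum Math. Sigma 9 (2021).
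- [HMMS] T. Hausel, A. Mellit, A. Minets, O. Schiffmann, *P=W via $\mathcal H_2$*, arXiv:2209.05429.
- [Ka] D. Kaledin, *On the coordinate ring of a projective Poisson scheme*, Math. Res. Lett. 13 (2006).
- [Ki] Y.-J. Kim, *The Néron model of a higher-dimensional Lagrangian fibration*, arXiv:2410.21193.
- [LS] C. LeBrun, S. Simanca, *Extremal Kähler metrics and complex deformation theory*, Geom. Funct. Anal. 4 (1994).
- [Ma] D. Matsushita, *Equidimensionality of Lagrangian fibrations on holomorphic symplectic manifolds*, Math. Res. Lett. 7 (2000); *Higher direct images of dualizing sheaves of Lagrangian fibrations*, Amer. J. Math. 127 (2005).
- [MGA] *Meromorphic group actions and the support theorem for Lagrangian fibrations*, arXiv:2607.12312.
- [MS] D. Maulik, J. Shen, *The P=W conjecture for $\mathrm{GL}_n$*, Ann. of Math. 200 (2024).
- [MSY] D. Maulik, J. Shen, Q. Yin, *Perverse filtrations and Fourier transforms*, arXiv:2308.13160; *Dualizable abelian fibrations*, arXiv:2602.19318.
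- [Ng] B. C. Ngô, *Le lemme fondamental pour les algèbres de Lie*, Publ. Math. IHÉS 111 (2010).
- [Pr] *Fourier duality on compactified Prym fibrations*, arXiv:2609.31604.
- [Sch] C. Schnell, *Hodge theory and Lagrangian fibrations on holomorphic symplectic manifolds*, arXiv:2303.05364.
- [SL] *Multiplicativity of the perverse filtration in the $\mathrm{SL}_n$ case*, arXiv:2610.03096.
- [Su] T. Su, *The P=W conjecture for reductive groups*, arXiv:2611.39492.
- [SY] J. Shen, Q. Yin, *Topology of Lagrangian fibrations and Hodge theory of hyper-Kähler manifolds*, arXiv:1812.10673.
- [To] *Weight decomposition for toroidal abelian fibrations*, arXiv:2608.14337.
- [WWY] B. Wang, S. Wang, C. Yu, *Compatibility of perverse truncation of Ngô fibrations*, arXiv:2610.39945.
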